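\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand\vol{\mathrm{vol}}
\newcommand\nvol{\widehat{\mathrm{vol}}}
\newcommand\ord{\mathrm{ord}}
\newcommand\Per{\mathrm{Per}}
\newcommand\Ent{\mathrm{Ent}}
\newcommand\DF{\mathrm{DF}}
\newcommand\Mab{\mathrm{M}}
\newcommand\JJ{\mathrm{J}}
\newcommand\Xdiv{X^{\mathrm{div}}}
\newcommand\lmax{\lambda_{\max}}
\newcommand\bbc{\mathbb{C}}
\newcommand\bbp{\mathbb{P}}
\newcommand\bbq{\mathbb{Q}}
\newcommand\bbr{\mathbb{R}}
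\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fm{\mathfrak{m}}
\newcommand\bsni{\bigskip\noindent}

\title{Uniform K-stability at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a polarised klt pair of dimension $n\geq 2$ which is uniformly K-stable for the $L^1$ norm is also uniformly K-stable for the $L^{n/(n-1)}$ norm, the one originally proposed by Sz\'ekelyhidi. More precisely, we determine \textit{all} the rearrangement-invariant norms for which a uniformly K-stable pair remains so. The main step is a Sobolev inequality for test configurations, whose optimal constant is computed by the smallest normalised volume of a point of the pair.
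\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction.}

Let $X$ be a normal complex projective variety of dimension $n\geq 2$, let $B$ be an effective $\bbq$-divisor with $K_X+B$ $\bbq$-Cartier, and let $L$ be an ample line bundle of volume $V=L^n$. A test configuration $\phi$ for $(X,L)$ has a Donaldson--Futaki invariant $\DF(\phi)$ and a \textit{Duistermaat--Heckman measure} $\nu$, the limit distribution of its weights. If $\bar\lambda$ is the barycentre of $\nu$, one sets
$$\|\phi\|_r:=\left(\int_\bbr|\lambda-\bar\lambda|^r\,d\nu(\lambda)\right)^{1/r},$$
and one says that $(X,B;L)$ is \textit{$L^r$-uniformly K-stable} if $\DF\geq\delta\|\cdot\|_r$ for some $\delta>0$. The condition gets stronger as $r$ grows.

Uniform K-stability was introduced by Sz\'ekelyhidi \cite[Section 3.1.1]{sze}, as the condition that should enter the Yau--Tian--Donaldson conjecture on constant scalar curvature K\"ahler (cscK) metrics. Guided by toric varieties, he proposed the $L^2$ norm for surfaces, and in general the exponent
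$$p:=\frac{n}{n-1},$$
which we fix from now on.

The theory then developed around $r=1$, following Dervan \cite{dervan} and Boucksom--Hisamoto--Jonsson \cite{bhj}, and this weakest notion is the one now simply called \textit{uniform K-stability}. Trusiani \cite{trusiani} recently completed the proof that, once automorphisms are taken into account, it characterises the existence of cscK metrics.

Sz\'ekelyhidi expected $p$ to be the threshold for $L^r$-uniform K-stability. One half of this was confirmed in \cite[Section 8]{bhj}: no pair is $L^r$-uniformly K-stable when $r>p$. In this paper we settle the remaining range $1<r\leq p$, for all pairs.

We can in fact treat all norms at once. Call a norm on bounded random variables \textit{symmetric} if it only depends on the distribution of $|f|$ and is monotone in $|f|$. Any such norm gives a number $\|\phi\|:=\|\lambda-\bar\lambda\|$, hence a notion of $\|\cdot\|$-uniform K-stability. Examples are the \textit{Lorentz norms}
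$$\|f\|_{p,q}:=\left(q\int_0^\infty x^{q-1}\,\nu(|f|>x)^{q/p}\,dx\right)^{1/q},\qquad 1\leq q\leq p,$$
for which $\|f\|_{p,p}=\|f\|_p\leq\|f\|_{p,1}$. The answer reads as follows.

\bsni\textbf{Main Theorem (\ref{thm_main}).} Let $\|\cdot\|$ be a symmetric norm. Then $(X,B;L)$ is $\|\cdot\|$-uniformly K-stable if and only if it is uniformly K-stable and, for some $C>0$,
\begin{enumerate}
\item $\|\cdot\|\leq C\|\cdot\|_{p,1}$, if $(X,B)$ is klt;
\item $\|\cdot\|\leq C\|\cdot\|_1$, if $(X,B)$ is not klt.
\end{enumerate}
In particular, for $1<r\leq \frac n{n-1}$, a pair is $L^r$-uniformly K-stable if and only if it is klt and uniformly K-stable.

\bsni\textit{Remark 1.} Together with \cite{trusiani}, our results give the Yau--Tian--Donaldson conjecture with Sz\'ekelyhidi's norm, for any automorphism group (Corollary \ref{coro_ytd}). On the other hand, the notions do differ for singular varieties. A canonically polarised variety which is log canonical but not klt is uniformly K-stable by \cite[Corollary D]{bhj}, while it is not $L^r$-uniformly K-stable for any $r>1$.

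\bsni\textit{Remark 2.} Behind the theorem is a sharp inequality which involves no stability assumption. Let $\Ent$ and $\JJ$ be the non-Archimedean entropy and J-functional, and let $\nvol(x)$ be Li's normalised volume of the pair at $x$. For any klt pair and any $q\in[1,p]$, we prove in Theorem \ref{thm_sobolev} that
$$\binom{nq}{q}^{1/q}\left(\frac{\inf_{x\in X}\nvol(x)}{V}\right)^{1/n}\|\phi\|_{p,q}\leq \Ent(\phi)+C\,\JJ(\phi),$$
and that the constant on the left cannot be improved. For the $L^2$ norm on a smooth surface, it is $2\sqrt{6/V}$. That the inequality holds \textit{at} the optimal constant is an algebraic counterpart of the theorem of Hebey--Vaugon \cite{hv} on Riemannian Sobolev inequalities.

\bsni\textit{Remark 3.} The toric case of the $L^p$ inequality, without the sharp constant, goes back to \cite[Section 4.2]{sze}. Higher moments have also been compared with the first one by Zhang \cite{zhang}, for a single valuation, and by Berman \cite{berman}, for special test configurations of Fano varieties. The closest earlier work is analytic: Di Nezza--Guedj--Lu \cite{dgl} proved that potentials of finite entropy on a K\"ahler manifold lie in $\cE^{n/(n-1)}$. For $X$ smooth and $B=0$, an estimate $\|\phi\|_p\leq C\,\Ent(\phi)$ with a non-sharp constant can be extracted from their Moser--Trudinger inequality and the slope formulas of \cite{hisamoto,bhj2}, although we have not seen it stated. Our proof is algebraic and does not use these results. To our knowledge the singular case, the Lorentz endpoint, the classification of norms and the optimal constants have not been obtained for test configurations before.

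\bsni\textbf{Ideas for the proof.} We follow the route of Federer--Fleming \cite{ff} to the classical Sobolev inequality, which goes through a coarea formula and an isoperimetric inequality. The role of domains is played by effective divisors $N$ on birational models of $X$ such that $L-N$ is semiample. Their \textit{covolume} is $V-(L-N)^n$, and their \textit{perimeter} is a sum of log discrepancies weighted by degrees. A test configuration amounts to a convex path $N_\tau$ of such divisors, an algebraic form of the test curves of Ross--Witt Nystr\"om \cite{rwn}. Along this path, the covolume gives the distribution function of $\nu$, and the perimeter integrates to the entropy. For smooth $X$, the perimeter and its relation with the entropy appear in work of Xia \cite{xia}.

The heart of the paper is an exact isoperimetric inequality for divisors of small covolume. For a divisor lying over one point, it reduces to the comparison between multiplicity and log canonical threshold of de Fernex--Ein--Musta\c t\u a \cite{dfem} and Liu \cite{liu}. A general divisor can be spread over subvarieties of any dimension and degree. We use multiplier ideals to show that it splits into a part lying over boundedly many points, and a \textit{thin} part whose coefficients are very small compared with the log discrepancies. The thin part costs so much perimeter that it pays for all the error terms.

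This gives the optimal constant for $q=1$. When $q>1$ one needs more, because the distribution of weights can never be close to that of an indicator function. Over a point, the $n$-th root of the covolume is convex along the path, by Teissier's inequality. We show that the thin part also pays for the failure of this convexity, and conclude with an inequality for convex functions of one variable.

\bsni\textbf{Structure of the paper.} The first section recalls what we need about volumes, test configurations and symmetric norms.

The second section concerns linear series only, and ends with the isoperimetric inequality (Theorem \ref{thm_iso}).

In the third section we establish the coarea formula, then the Sobolev inequality (Theorem \ref{thm_sobolev}), and finally the main result (Theorem \ref{thm_main}). We close with some consequences and a question.

\section{Test configurations and their norms.}

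We keep the notation $X,B,L,V,n,p$ of the introduction. The pair is only assumed to be klt where we say so.

\subsection{Valuations and volumes.}

A \textit{model} is a smooth projective variety $Y$ with a birational morphism to $X$. We identify divisors with their pullbacks to higher models. In particular, we write $L$ for the pullback of $L$ to any model. A nonzero ideal $\fa\subset\cO_X$ defines a divisor $Z(\fa)$ on any high enough model, by $\fa\cdot\cO_Y=\cO_Y(-Z(\fa))$.

Let $\Xdiv$ be the set of valuations $c\,\ord_E$, where $E$ is a prime divisor on a model and $c\in\bbq_{\geq0}$. It contains the trivial valuation $v_0$. We write $A(c\,\ord_E)=cA(E)$ for the log discrepancy with respect to $(X,B)$. The following facts will be used throughout.
\begin{enumerate}
\item[(V1)] On a smooth projective variety of dimension $m$, the volume is a locally Lipschitz function of the numerical class, and is $C^1$ on the big cone. Its differential at a big and nef class $P$ is $mP^{m-1}$ (\cite[Section 2.2.C]{laz}, \cite[Theorem A]{bfj}).
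\item[(V2)] If $P,P'$ are nef classes on a model, then $P^{n-1}\cdot P'\geq (P^n)^{1-1/n}(P'^n)^{1/n}$ (\cite[Section 1.6.A]{laz}).
\item[(V3)] If $\fc,\fc'$ are ideals cosupported at a closed point, their multiplicities satisfy $e(\fc)=-(-Z(\fc))^n$ and Teissier's inequality $e(\fc\fc')^{1/n}\leq e(\fc)^{1/n}+e(\fc')^{1/n}$ (\cite[Section 1.6.B]{laz}).
\end{enumerate}

Assume now that $(X,B)$ is klt. If $v$ is centred at a closed point $x$, let $\vol(v):=\lim_m n!\,m^{-n}\dim\left(\cO_{X,x}/\{v\geq m\}\right)$. The \textit{normalised volume} \cite{li} is
$$\nvol(x):=\inf_v A(v)^n\vol(v),$$
over all valuations centred at $x$. It equals $n^n$ at a smooth point outside $B$ \cite{dfem,liu}. By Li--Xu \cite[Theorem 1.3]{lixu}, the infimum can be restricted to \textit{Koll\'ar components}. All we need to know about such a component $E$ is that it is the only exceptional divisor of a projective birational morphism $X'\to X$, with $X'$ normal, which is an isomorphism away from $x$ and for which $-E$ is $\bbq$-Cartier and relatively ample. Then $\vol(\ord_E)=-(-E)^n$. We set
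$$\beta:=\inf_{x\in X}\nvol(x)^{1/n}.$$

\subsection{Test configurations.}\label{subsect_tc}

We refer to \cite[Sections 4--8]{bhj} and \cite[Section 2]{bj} for this subsection. Test configurations are normal and semiample, and are taken up to pullback. They are then in bijection with the functions on $\Xdiv$ of the form
\begin{equation}\label{eq_fs}
\phi(v)=\max_j\left(\tau_j-m^{-1}v(s_j)\right),
\end{equation}
where $(s_j)$ is a finite family of nonzero sections of some $mL$ without common zeroes, and $\tau_j\in\bbq$. The \textit{trivial} ones are the constants.

Any $\phi$ has a representative $(\cX,\cL)$, compactified over $\bbp^1$, which is smooth and dominates $X\times\bbp^1$. Write $\sum_{i\geq 0} b_i\cE_i$ for its central fibre, with $\cE_0$ the strict transform of $X\times\{0\}$. The restriction $v_i$ of $b_i^{-1}\ord_{\cE_i}$ to $\bbc(X)$ lies in $\Xdiv$, and it is trivial only for $i=0$. Omitting pullbacks, we have $\cL=L+\sum_i b_i\phi(v_i)\cE_i$.

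The filtration of $\phi$ is given by
\begin{equation}\label{eq_filt}
\cF^\lambda H^0(X,kL)=\{s:\ v(s)+k\phi(v)\geq\lambda\text{ for all }v\in\Xdiv\},
\end{equation}
and it is enough to test the condition at the $v_i$. Indeed, for $k$ divisible and $\lambda$ an integer, both conditions say that $t^{-\lambda}s$ extends across the central fibre as a section of $k\cL$, where $t$ is the coordinate on $\bbp^1$. The general case follows by taking powers of $s$ and approximating $\lambda$ from below.

Let $\lmax:=\phi(v_0)=\max\phi$. The Duistermaat--Heckman measure $\nu$ is the compactly supported probability measure on $(-\infty,\lmax]$ such that
\begin{equation}\label{eq_dh}
V\,\nu(\lambda\geq\tau)=\lim_k n!\,k^{-n}\dim\cF^{k\tau}H^0(X,kL)\qquad\text{for }\tau<\lmax.
\end{equation}
It is a Dirac mass only if $\phi$ is trivial. Its barycentre is $\bar\lambda=\cL^{n+1}/((n+1)V)$, and the functional $\JJ(\phi):=\lmax-\bar\lambda$ satisfies $c_n\JJ\leq\|\cdot\|_1\leq2\JJ$ for some $c_n>0$. The \textit{entropy} and the \textit{Mabuchi functional} are
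$$\Ent(\phi):=V^{-1}\sum_i b_iA(v_i)\,\cL^n\cdot\cE_i,\qquad \Mab(\phi):=\Ent(\phi)+V^{-1}(K_X+B)\cdot\cL^n+\bar S\bar\lambda,$$
where $\bar S=-nV^{-1}(K_X+B)\cdot L^{n-1}$. These three functionals are unchanged when a constant is added to $\phi$.

One has $\DF\geq\Mab$, with equality after a sufficiently divisible base change. A base change of order $d$ multiplies both $\Mab$ and $\lambda$ by $d$. Thus, for any symmetric norm, the conditions $\DF\geq\delta\|\cdot\|$ and $\Mab\geq\delta\|\cdot\|$ are equivalent, and we work with the latter.

\begin{lemma}\label{lem_mabent}
There is $C>0$ such that $|\Mab-\Ent|\leq C\JJ$.
\end{lemma}
\begin{proof}
We may assume $\lmax=0$, so that $\cD:=\cL-L\leq0$ and $\JJ=-\bar\lambda$. If $\Theta$ is nef on $X$, then $\Theta\cdot\cL^n=\sum_{j<n}\Theta\cdot\cD\cdot\cL^j\cdot L^{n-1-j}\leq0$. Likewise $\cD\cdot\cL^n\leq0$. Choosing $c$ with $cL\pm(K_X+B)$ nef, we get
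$$|(K_X+B)\cdot\cL^n|\leq c\,|L\cdot\cL^n|\leq c\,|\cL^{n+1}|=c(n+1)V\JJ.\qedhere$$
\end{proof}

We will also use the following result, which builds on work of Odaka.

\begin{theorem}[{\cite[Theorem C and Section 9]{bhj}}]\label{thm_bhj}
If $\Mab\geq0$, then $(X,B)$ is log canonical. If $(X,B)$ is log canonical but not klt, there is a nontrivial test configuration with zero entropy.
\end{theorem}

\subsection{Symmetric norms.}

A \textit{symmetric norm} is a norm on $L^\infty[0,1]$ such that $\|f\|\leq\|g\|$ whenever $|\{|f|>x\}|\leq|\{|g|>x\}|$ for all $x\geq0$. It makes sense for bounded functions on any probability space, and we normalise it by $\|1\|=1$. The Lorentz norms of the introduction are symmetric norms \cite[Chapter 4]{bs}. The \textit{fundamental function} of the norm is the nondecreasing function $\psi(\sigma):=\|\mathbf 1_{[0,\sigma]}\|$.

\begin{lemma}\label{lem_sym}
\begin{enumerate}
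\item If $f$ vanishes outside a set of measure $\sigma>0$, then $\psi(\sigma)\|f\|_1\leq\sigma\|f\|$. In particular $\|\cdot\|_1\leq\|\cdot\|$.
\item If $\psi(\sigma)\leq C\sigma^\alpha$ for all $\sigma$, with $\alpha>0$, then $\|f\|\leq C\int_0^\infty|\{|f|>x\}|^\alpha\,dx$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $f$ is nonnegative and nonincreasing. If $f$ is constant on each of $m$ equal subintervals of $[0,\sigma]$, (1) follows by averaging its $m$ cyclic permutations. If $f$ is a step function, (2) follows by writing $f$ as a positive combination of the indicators of its superlevel sets. In both cases one concludes by approximating $f$ from below, in $L^1$ for (1) and uniformly for (2).
\end{proof}

\section{The isoperimetric inequality for linear series.}

\subsection{Covolume and perimeter.}

\begin{definition}
Let $N$ be an effective $\bbr$-divisor on a model, with $P:=L-N$ nef. Its \textit{covolume} and its \textit{perimeter} are
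$$D(N):=V-P^n,\qquad \Per(N):=n\sum_{E\subset\mathrm{Supp}\,N}A(E)\,P^{n-1}\cdot E.$$
We call $N$ a \textit{base divisor} if it is a $\bbq$-divisor and $P$ is semiample.
\end{definition}

Both numbers are independent of the model, by the projection formula. The covolume is nonnegative and nondecreasing in $N$. Every base divisor can be written as $m^{-1}Z(\fa)$, with $\fa$ the base ideal of a linear series in $|mL|$.

For the rest of this section $(X,B)$ is klt, and we fix $d$ such that $dL$ is very ample.

\begin{example}\label{ex_kollar}
Let $E$ be a Koll\'ar component and $e:=\vol(\ord_E)$. For small rational $t\geq0$, the pullback of $tE$ to a model is a base divisor, with
$$D(tE)=et^n,\qquad\Per(tE)=nA(E)e\,t^{n-1}=nA(E)e^{1/n}D(tE)^{1-1/n}.$$
Here $A(E)e^{1/n}$ can be made arbitrarily close to $\beta$. Our goal is to show that no base divisor of small covolume does better.
\end{example}

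We start with divisors lying over finitely many points. Let $S\subset X$ be a finite set, possibly empty, with ideal $\fm_S$, and let $R\in\bbq_{>0}$. A divisor is \textit{of type $(S,R)$} if it can be written as $m^{-1}Z(\fc)$, with $mR$ an integer and $\fc\supset\fm_S^{mR}$. This class is stable under rational convex combinations.

\begin{lemma}\label{lem_local}
Assume $Rd|S|\leq1$, and let $G,G_0,G_1$ be of type $(S,R)$. Then:
\begin{enumerate}
\item $G$ is a base divisor;
\item $\beta\,v(G)\leq D(G)^{1/n}A(v)$ for all $v\in\Xdiv$;
\item $D((1-\theta)G_0+\theta G_1)^{1/n}\leq(1-\theta)D(G_0)^{1/n}+\theta D(G_1)^{1/n}$ for all rational $\theta\in[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $G=m^{-1}Z(\fc)$ and $j=mR$, and embed $X$ by $dL$. We claim that $\fc$ is generated by forms of degree $j|S|$. Away from $S$, use the products $\prod_{y\in S}l_y^j$, where $l_y$ is a linear form vanishing at $y$. Now let $x\in S$ and $a\in\fc_x$, and choose the $l_y$ with $y\neq x$ nonzero at $x$. Forms of degree $j$ surject onto $\cO_{X,x}/\fm_x^{j+1}$, so there is such a form $F$ with $F\prod_{y\neq x}l_y^j\equiv a$ modulo $\fm_x^{j+1}\subset\fm_x\fc_x$. This product lies in $\fc$, and the claim follows from Nakayama's lemma. Since $jd|S|\leq m$, we get (1).

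As $L$ is trivial on the components of $G$, (V3) gives $D(G)=m^{-n}\sum_{x\in S}e(\fc_x)$. If $v(G)>0$, then $v$ is centred at some $x\in S$, and the inclusions $\fc_x^k\subset\{v\geq kv(\fc)\}$ give $v(\fc)^n\vol(v)\leq e(\fc_x)$. Since $\beta^n\leq A(v)^n\vol(v)$, this proves (2). Finally, (3) follows from Teissier's inequality at each point and the triangle inequality in $\ell^n(S)$.
\end{proof}

If $N=m^{-1}Z(\fa)$ is a base divisor, with $m$ chosen so that $mR$ is an integer, we set
$$N^{S,R}:=m^{-1}Z(\fa+\fm_S^{mR}).$$
This divisor is of type $(S,R)$, and $v(N^{S,R})=\min(v(N),R\,v(\fm_S))$ for all $v$. In particular $N^{S,R}\leq N$.

\subsection{Concentration of small divisors.}

Fix a finite morphism $f:X\to\bbp^n$ with $f^*\cO(1)=dL$. Let $\Gamma$ be the sum of $B$ and the ramification divisor, so that $\Gamma$ is effective and $\bbq$-Cartier. If $w$ denotes the restriction of $v\in\Xdiv$ to $\bbc(\bbp^n)$, then $A_{\bbp^n}(w)=A(v)+v(\Gamma)$ \cite[proof of Proposition 5.20]{km}. Since $(X,B+\varepsilon\Gamma)$ is klt for some $\varepsilon>0$, there is $C_1>0$ with
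\begin{equation}\label{eq_proj}
A_{\bbp^n}(w)\leq C_1A(v)\qquad\text{for all }v\in\Xdiv.
\end{equation}
If $v$ is centred at a closed point then $\vol(w)\leq\vol(v)$, and so $\beta\geq n/C_1>0$.

\begin{proposition}\label{prop_conc}
For each $\eta>0$, there are $h_0>0$ and an integer $C\geq1$ with the following property. If $0<h\leq h_0$ and $N$ is a base divisor with $D(N)\leq h^n$, then there is a set $S\subset X$ of at most $C$ points such that
$$v(N)\leq h\left(\eta A(v)+C\,v(\fm_S)\right)\qquad\text{for all }v\in\Xdiv.$$
\end{proposition}
\begin{proof}
Set $r:=\lceil d^n(C_1/\eta+1)^n\rceil$ and $k:=\lceil C_1/(\eta h)\rceil$. We choose $h_0<1/d$ so small that $k>r$. Note that $(kdh)^n\leq r$.

We first transfer $N$ to $\bbp^n$. Let $U_j\subset H^0(\bbp^n,\cO(j))$ be the space of forms $s$ with $\mathrm{div}(f^*s)\geq jdN$. The $U_j$ form a graded linear series. The codimension of $U_j$ is at most that of $H^0(\lfloor jd(L-N)\rfloor)$ in $H^0(jdL)$, so that
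\begin{equation}\label{eq_uj}
\dim U_j\geq(1-d^nh^n)\,j^n/n!-o(j^n).
\end{equation}
Let $\fb_j$ be the base ideal of $U_j$, and let $\cJ:=\cJ(k\cdot\fb_\bullet)$ be the asymptotic multiplier ideal, equal to $\cJ(\frac kj\cdot\fb_j)$ for $j$ divisible. We use three of its standard properties \cite[Sections 9.4, 11.1, 11.2]{laz}. By subadditivity, $\fb_{kj}\subset\cJ^j$. By Nadel vanishing, $\cJ$ is $k$-regular, so that $\cJ(k)$ is globally generated. By definition, $w(\cJ)\geq\frac kjw(\fb_j)-A_{\bbp^n}(w)$ for $j$ divisible. Since $w(\fb_j)\geq jd\,v(N)$, the last property and \eqref{eq_proj} give
\begin{equation}\label{eq_mult}
k\,v(N)\leq C_1A(v)+w(\cJ).
\end{equation}

Next we bound the distinguished subvarieties of $\cJ$, as Ein--Lazarsfeld do in \cite{el}. Let $\mu$ be the normalised blow-up of $\cJ$, let $Z=\sum_ir_iF_i$ be the Cartier divisor cut out by $\cJ$, and set $H:=\mu^*\cO(1)$. The divisor $Q:=kH-Z$ is globally generated and $\mu$-ample. Since $U_{kj}\subset H^0(jQ)$, \eqref{eq_uj} gives $Q^n\geq k^n(1-d^nh^n)$. Writing $d_i:=\dim\mu(F_i)$, the number $H^{d_i}\cdot Q^{n-1-d_i}\cdot F_i$ is a positive integer. Therefore
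$$r\geq(kH)^n-Q^n=\sum_{a=0}^{n-1}(kH)^a\cdot Q^{n-1-a}\cdot Z\geq\sum_ir_ik^{d_i}.$$
As $k>r$, all the $d_i$ vanish. Thus the cosupport $S'$ of $\cJ$ has at most $r$ points, and $r_i\leq r$ for all $i$. By normality the pullback of $\fm_{S'}^r$ is then contained in $\cO(-Z)$, whence $w(\cJ)\leq r\,w(\fm_{S'})$.

Finally, let $l$ be the largest length of a fibre of $f$, and let $S:=f^{-1}(S')$. Then $|S|\leq lr$ and $\fm_S^l\subset\fm_{S'}\cO_X$, so that $w(\cJ)\leq lr\,v(\fm_S)$. We conclude by dividing \eqref{eq_mult} by $k\geq C_1/(\eta h)$.
\end{proof}

\begin{corollary}\label{coro_lct}
There is $D_1>0$ such that every base divisor $N$ with $D(N)\leq D_1$ satisfies $\beta\,v(N)\leq D(N)^{1/n}A(v)$ for all $v\in\Xdiv$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop_conc} with $\eta=1/(2\beta)$. Set $R:=1/(dC)$ and $h_1:=\min(h_0,R/(2C))$, and take $0<D_1<h_1^n$. If the inequality fails for some $N$ and $v$, then $\beta\,v(N)>hA(v)$ for some $h$ with $D(N)^{1/n}<h\leq h_1$. The proposition gives a set $S$ with $v(N)\leq\frac12v(N)+Ch\,v(\fm_S)$. Hence $v(N)\leq R\,v(\fm_S)$, that is, $v(N)=v(N^{S,R})$. Since $D(N^{S,R})\leq D(N)$, this contradicts Lemma \ref{lem_local}(2).
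\end{proof}

\subsection{The inequality and its remainder term.}

\begin{theorem}\label{thm_iso}
Let $(X,B)$ be klt and let $K\geq0$. There is $D_0\in(0,V/2]$ such that every base divisor $N$ of covolume $0<D\leq D_0$ satisfies
\begin{equation}\label{eq_iso}
\Per(N)\geq n\beta\,D^{1-1/n}.
\end{equation}
More precisely, assume that $N\leq(1-\theta)N_0+\theta N_1$, where $\theta\in[0,1]$ is rational and $N_0,N_1$ are base divisors of covolume at most $D_0$. Then, with $g:=(1-\theta)D(N_0)^{1/n}+\theta D(N_1)^{1/n}$,
\begin{equation}\label{eq_isorem}
\Per(N)\geq n\beta\,D^{1-1/n}\left(1+K\left(1-\frac{g^n}{D}\right)\right).
\end{equation}
\end{theorem}

The constant $n\beta$ is optimal, by Example \ref{ex_kollar}.

\begin{proof}
Since \eqref{eq_iso} is the case $N_0=N_1=N$, we prove \eqref{eq_isorem}. Set $b:=1+4n+2nK$. Let $h_0$ and $C$ be given by Proposition \ref{prop_conc} for $\eta=1/(2b\beta)$, and set $R:=1/(2dC)$. We choose $D_0>0$ with
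$$D_0\leq\min(V/2,\,D_1,\,h_0^n),\qquad 2bC\,D_0^{1/n}\leq R.$$
Let $S$ be the set given by the proposition for $N$ and $h:=D^{1/n}$. Define
$$N':=N^{S,R},\qquad N'':=(1-\theta)N_0^{S,R}+\theta N_1^{S,R}.$$
By Lemma \ref{lem_local}, $N'$, $2N'$ and $N''$ are base divisors, and $D(N'')\leq g^n$. We work on a model carrying all these divisors, and we write $N=\sum_Et_EE$ and $P:=L-N$.

\bigskip\noindent\textit{Step 1: thin and thick components.} Call a component $E$ of $N$ \textit{thin} if $b\beta\,t_E\leq hA(E)$, and \textit{thick} otherwise. Let $T:=\sum_{E\text{ thin}}t_EE$. By Corollary \ref{coro_lct}, every component satisfies $\beta t_E\leq hA(E)$. Since $P$ is nef, it follows that
\begin{equation}\label{eq_step1}
\frac{h}{n\beta}\Per(N)\geq P^{n-1}\cdot N+(b-1)\,P^{n-1}\cdot T.
\end{equation}
If $E$ is thick, Proposition \ref{prop_conc} gives $t_E\leq\frac12t_E+Ch\,\ord_E(\fm_S)$, whence
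$$A(E)\leq b\beta\,t_E/h\leq2b\beta C\,\ord_E(\fm_S).$$
By Corollary \ref{coro_lct} again, the coefficient along $E$ of \textit{any} base divisor of covolume at most $D_0$ is bounded by $2bCD_0^{1/n}\ord_E(\fm_S)\leq R\,\ord_E(\fm_S)$. The operation $(\cdot)^{S,R}$ thus leaves the coefficients of $N$, $N_0$ and $N_1$ along $E$ unchanged. We conclude that
$$N'\geq N-T\qquad\text{and}\qquad N''\geq N-T.$$

\bigskip\noindent\textit{Step 2: the thin part controls the loss of covolume.} We claim that, for any base divisor $G\geq N-T$,
\begin{equation}\label{eq_step2}
D-D(G)\leq2n\,P^{n-1}\cdot T.
\end{equation}
Write $W:=P^n$ and $W_G:=(L-G)^n$, so that the left-hand side is $W_G-W$. There is nothing to prove unless $W<W_G$. In that case, (V2) and the concavity of the $n$-th root give
\begin{align*}
P^{n-1}\cdot T\geq P^{n-1}\cdot(L-G)-W&\geq W^{1-1/n}\left(W_G^{1/n}-W^{1/n}\right)\\
&\geq\frac1n\left(\frac{W}{W_G}\right)^{1-1/n}(W_G-W).
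\end{align*}
Since $W\geq V/2\geq W_G/2$, the claim follows.

\bigskip\noindent\textit{Step 3: the defect of homogeneity.} If $N$ lay over finitely many points, we would have $P^{n-1}\cdot N=D$. To estimate the difference in general, let $P':=L-N'$. As $L$ is trivial on the components of $N'$, we have $L\cdot P'^{n-1}=V$, and therefore
$$D-P^{n-1}\cdot N=V-L\cdot P^{n-1}=L\cdot(P'^{n-1}-P^{n-1}).$$
The curve class
$$P'^{n-1}-P^{n-1}=(N-N')\cdot\sum_{j=0}^{n-2}P'^j\cdot P^{n-2-j}$$
is nonnegative on nef divisors, and $2P'-L=L-2N'$ is nef. Using also $P'\cdot P^{n-1}\geq P^n$ and \eqref{eq_step2}, we obtain
\begin{equation}\label{eq_step3}
D-P^{n-1}\cdot N\leq2P'\cdot(P'^{n-1}-P^{n-1})\leq2(D-D(N'))\leq4n\,P^{n-1}\cdot T.
\end{equation}

We now insert \eqref{eq_step3} in \eqref{eq_step1}, and apply \eqref{eq_step2} to $N''$. By the choice of $b$,
$$\frac{h}{n\beta}\Per(N)\geq D+2nK\,P^{n-1}\cdot T\geq D+K(D-g^n),$$
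which is \eqref{eq_isorem}.
\end{proof}

\section{The Sobolev inequality and uniform K-stability.}

\subsection{Test configurations as convex paths.}

In this subsection the pair is arbitrary. A \textit{convex path} is a family $(N_\tau)_{\tau\leq\lambda_0}$ of effective $\bbr$-divisors on a model, with $\lambda_0\in\bbq$, such that:
\begin{enumerate}
\item $\tau\mapsto N_\tau$ is continuous, convex, piecewise affine with finitely many break points, all rational, and zero for $\tau\ll0$;
\item $N_\tau$ is a base divisor for every rational $\tau$.
\end{enumerate}
Such a path is nondecreasing, and $L-N_\tau$ is nef for all $\tau$. By convexity, $L-N_\tau$ is big for $\tau<\lambda_0$.

\begin{lemma}\label{lem_path}
For any test configuration $\phi$, there is a convex path $(N_\tau)_{\tau\leq\lmax}$ such that
\begin{equation}\label{eq_path}
v(N_\tau)=\sup_{c\in\bbq_{>0}}\frac{\tau-\phi(cv)}{c}\qquad\text{for all }v\in\Xdiv.
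\end{equation}
It satisfies $\cF^{k\tau}H^0(X,kL)=H^0(\lfloor k(L-N_\tau)\rfloor)$ and $\nu(\lambda<\tau)=D(N_\tau)/V$ for all $\tau\leq\lmax$. Conversely, every convex path arises in this way.
\end{lemma}
\begin{proof}
Write $\phi$ as in \eqref{eq_fs}, so that $\lmax=\max_j\tau_j$. Fix $v$ and set $x_j:=v(s_j)/m$. With $u=1/c$, the right-hand side of \eqref{eq_path} is $\sup_{u>0}\min_j(x_j+u(\tau-\tau_j))$. This is the value at $\tau$ of the largest convex nondecreasing function which is at most $x_j$ at each $\tau_j$. It is affine between consecutive $\tau_j$, and equal to $\min_jx_j=0$ for $\tau\leq\min_j\tau_j$. It is also the minimum of $\sum_j\theta_jx_j$ over the polytope
$$\Big\{\theta_j\geq0,\ \sum_j\theta_j=1,\ \sum_j\theta_j\tau_j\geq\tau\Big\}.$$
If $\tau$ is rational, let $k$ be a common denominator for the vertices $\theta$ of this polytope, and let $\fa$ be the base ideal of the corresponding sections $\prod_js_j^{k\theta_j}$ of $kmL$. Then $N_\tau:=(km)^{-1}Z(\fa)$ is a base divisor satisfying \eqref{eq_path}. The path is obtained by interpolating the $N_{\tau_j}$ on a common model. The description of $\cF$ is a restatement of \eqref{eq_filt}. That of $\nu$ follows from \eqref{eq_dh} for $\tau<\lmax$, and by left-continuity for $\tau=\lmax$.

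Conversely, given a convex path, let $\tau_1<\dots<\tau_r=\lambda_0$ be rational numbers including all its break points, so that $N_{\tau_1}=0$. The function $\phi(v):=\max_j(\tau_j-v(N_{\tau_j}))$ is of the form \eqref{eq_fs}, and by the above its path is the given one.
\end{proof}

In particular, restricting a path to $(-\infty,\tau]$, with $\tau$ rational, gives a new test configuration, which we call a \textit{truncation}. Its effect is to replace each weight $\lambda$ with $\min(\lambda,\tau)$. On filtrations, this is a case of the modification by convex functions of Reboulet--Witt Nyström \cite[Section 2.2]{flats}.

We now prove the coarea formula. Compare \cite{xia} for the smooth case.

\begin{proposition}\label{prop_coarea}
For any test configuration $\phi$,
$$\Ent(\phi)=V^{-1}\int_{-\infty}^{\lmax}\Per(N_\tau)\,d\tau.$$
\end{proposition}
\begin{proof}
We use the notation of Section \ref{subsect_tc}. Adding a constant to $\phi$ only translates the path, so we may assume that $N_\tau=0$ for $\tau\leq0$ and that $\cL$ is big and nef. Let $\cG:=\sum_ib_iA(v_i)\cE_i$. By (V1),
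\begin{equation}\label{eq_entder}
\frac{d}{du}\Big|_{u=0}\vol(\cL+u\cG)=(n+1)V\,\Ent(\phi).
\end{equation}

Choose a model $Y$ carrying the path, on which $v_i=c_i\ord_{E_i}$ for all $i\neq0$. For $E$ among the $E_i$, set
$$t_E(\tau):=\max_{i:\,E_i=E}\frac{\tau-\phi(v_i)}{c_i},\qquad\text{and let}\qquad\xi_{\tau,u}:=L-\sum_E\big(t_E(\tau)-uA(E)\big)_+E.$$
Under the $\bbc^*$-action, the space of sections of $\lfloor k(\cL+u\cG)\rfloor$ is the direct sum, over all integers $\lambda\geq0$, of the spaces
$$\{t^{-\lambda}s:\ s\in H^0(X,kL),\ v_i(s)+k\phi(v_i)+kuA(v_i)\geq\lambda\text{ for all }i\}.$$
For $s\neq0$, the condition for $i=0$ reads $\lambda\leq k\lmax$, and the others read $s\in H^0(Y,\lfloor k\xi_{\lambda/k,u}\rfloor)$. These spaces decrease with $\lambda$, so by comparison with Riemann sums,
\begin{equation}\label{eq_slices}
\vol(\cL+u\cG)=(n+1)\int_0^{\lmax}\vol(\xi_{\tau,u})\,d\tau.
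\end{equation}

Fix $\tau<\lmax$ outside the finite set where some $t_E$ vanishes. Write $\xi:=\xi_{\tau,0}$ and $P:=L-N_\tau$. By \eqref{eq_path}, the divisor $G:=\xi-P$ is effective. Moreover $\vol(\xi)=\vol(P)$, since the sections of both divisors compute $\cF^{k\tau}$. This has two consequences. First, the function $\zeta\mapsto\vol(\xi+\zeta)-\vol(P+\zeta)$ is nonnegative and vanishes at $0$, so that by (V1) the differential of the volume at $\xi$ is $nP^{n-1}$. Second, $\vol(P+aG)$ is constant for $a\in[0,1]$, so that $P^{n-1}\cdot E=0$ for every component $E$ of $G$.

Each $E$ with $t_E(\tau)>0$ is a component of $N_\tau$, and all other components of $N_\tau$ are components of $G$. Therefore
$$\frac{d}{du}\Big|_{u=0}\vol(\xi_{\tau,u})=n\sum_{t_E(\tau)>0}A(E)\,P^{n-1}\cdot E=\Per(N_\tau).$$
The integrand in \eqref{eq_slices} is uniformly Lipschitz in $u$ near $0$. We can thus differentiate under the integral, and compare with \eqref{eq_entder}.
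\end{proof}

\begin{example}\label{ex_small}
Let $(X,B)$ be klt, and let $E$ and $e$ be as in Example \ref{ex_kollar}. For small rational $\varepsilon>0$, let $\phi_\varepsilon$ be the test configuration with path $(\tau_+E)_{\tau\leq\varepsilon}$, which is a deformation to the normal cone. Then $\nu(\lambda<\tau)=e\tau^n/V$ for $0\leq\tau\leq\varepsilon$, and
$$\Ent(\phi_\varepsilon)=\frac{A(E)e\,\varepsilon^n}{V},\qquad\JJ(\phi_\varepsilon)=\frac{e\,\varepsilon^{n+1}}{(n+1)V}.$$
With binomial coefficients defined by the Gamma function, Euler's beta integral reads
\begin{equation}\label{eq_beta}
q\int_0^1r^{(n-1)q}(1-r)^{q-1}\,dr=\binom{nq}{q}^{-1}.
\end{equation}
Since $\lambda-\bar\lambda$ and $\lambda-\varepsilon$ differ by the constant $\JJ(\phi_\varepsilon)$, we get
$$\|\phi_\varepsilon\|_{p,q}=\binom{nq}{q}^{-1/q}\left(\frac eV\right)^{1/p}\varepsilon^n+O(\varepsilon^{n+1}).$$
\end{example}

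\subsection{The sharp Sobolev inequality.}

The next lemma explains the shape of the remainder term in Theorem \ref{thm_iso}.

\begin{lemma}\label{lem_real}
Let $q\geq1$, and set $c:=n\binom{nq}{q}^{-1/q}$ and $K:=qc^{-q}$. Let $h\geq0$ be a continuous, nonincreasing, compactly supported function on $[0,\infty)$, and let $g$ be the largest convex function below $h$. Then
$$\left(q\int_0^\infty x^{q-1}h^{(n-1)q}\,dx\right)^{1/q}\leq c\int_{\{h>0\}}h^{n-1}\left(1+K\left(1-\frac{g^n}{h^n}\right)\right)dx.$$
\end{lemma}
\begin{proof}
We first treat the function $g$, which is nonnegative and nonincreasing. Let $w(x):=n\int_x^\infty g^{n-1}$ and $I:=w(0)$. Fix $x>0$ with $g(x)>0$. A supporting line of $g$ at $x$ has the form $y\mapsto a(1-y/y_0)$, with $a>0$ and $y_0>x$. Set $r:=1-x/y_0$ and $m:=a^{n-1}y_0$. Integrating the $(n-1)$-th power of this line over $[0,x]$ and over $[x,y_0]$ gives
$$I-w(x)\geq m(1-r^n),\qquad w(x)\geq mr^n.$$
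The function $\Phi(y,z):=(y+z)^{1/n}z^{1-1/n}-z$ is concave and nonnegative on $[0,\infty)^2$, hence nondecreasing in each variable. Therefore
$$x\,g(x)^{n-1}=m(1-r)r^{n-1}=\Phi(m(1-r^n),mr^n)\leq I^{1/n}w(x)^{1-1/n}-w(x).$$
We take $w$ as a new variable and then substitute $w=Ir^n$. By \eqref{eq_beta},
$$q\int_0^\infty x^{q-1}g^{(n-1)q}\,dx\leq\frac qn\int_0^I\left(I^{1/n}w^{1-1/n}-w\right)^{q-1}dw=\binom{nq}{q}^{-1}I^q.$$

Now let $\Lambda:=\int h^{n-1}$ and $Q:=\int_{\{h>0\}}h^{n-1}(1-g^n/h^n)$. We have $I\leq n\Lambda$ and $x\,h(x)^{n-1}\leq\Lambda$. Moreover $1-y^{(n-1)q}\leq q(1-y^n)$ for $y\in[0,1]$. Applying this to $y=g/h$, we conclude that
$$q\int_0^\infty x^{q-1}h^{(n-1)q}\,dx\leq c^q\Lambda^q+q^2\Lambda^{q-1}Q=c^q\left(\Lambda^q+qK\Lambda^{q-1}Q\right)\leq c^q(\Lambda+KQ)^q.\qedhere$$
\end{proof}

\begin{theorem}\label{thm_sobolev}
Let $(X,B)$ be klt, let $q\in[1,p]$, and set $\kappa_q:=\binom{nq}{q}^{1/q}\beta\,V^{-1/n}$. There is $C>0$ such that, for all test configurations $\phi$,
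$$\kappa_q\|\phi\|_{p,q}\leq\Ent(\phi)+C\,\JJ(\phi).$$
No such inequality holds with a constant larger than $\kappa_q$.
\end{theorem}
\begin{proof}
Let $c$ and $K$ be as in Lemma \ref{lem_real}, and let $D_0$ be given by Theorem \ref{thm_iso} for this $K$. Let $\tau_0$ be the largest $\tau\leq\lmax$ with $D(N_\tau)\leq D_0$. If $\tau_0<\lmax$, then $\nu(\lambda<\tau_0)=D_0/V$. In all cases, therefore, $\lmax-\tau_0\leq V\JJ(\phi)/D_0$. Setting $f:=(\tau_0-\lambda)_+$, we have
$$\lambda-\bar\lambda=-f+\left(\max(\lambda,\tau_0)-\bar\lambda\right),$$
and the last term lies between $\tau_0-\lmax$ and $\JJ(\phi)$. Hence
$$\|\phi\|_{p,q}\leq\|f\|_{p,q}+V\JJ(\phi)/D_0,$$
and it suffices to prove that $\kappa_q\|f\|_{p,q}\leq\Ent(\phi)$.

For $x\geq0$, let $h(x):=D(N_{\tau_0-x})^{1/n}$, so that $\nu(f>x)=h(x)^n/V$ by Lemma \ref{lem_path}. The largest convex function below $h$ is
$$g(x)=\inf\left\{(1-\theta)h(x_0)+\theta h(x_1):\ x=(1-\theta)x_0+\theta x_1,\ x_i\geq 0,\ \theta\in[0,1]\right\}.$$
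Suppose that $x>0$, that $h(x)>0$, and that $\tau_0-x$ is rational. By continuity of $h$, we can restrict the infimum to those $x_0,x_1,\theta$ for which $\tau_0-x_0$, $\tau_0-x_1$ and $\theta$ are rational. Since the path is convex, \eqref{eq_isorem} applies to each such choice, and yields
$$\Per(N_{\tau_0-x})\geq n\beta\,h(x)^{n-1}\left(1+K\left(1-\frac{g(x)^n}{h(x)^n}\right)\right).$$
The right-hand side is continuous, and the left-hand side is polynomial between the break points of the path. The inequality thus holds almost everywhere on $\{h>0\}$. As perimeters are nonnegative, Proposition \ref{prop_coarea} and Lemma \ref{lem_real} give
$$V\,\Ent(\phi)\geq\frac{n\beta}{c}\left(q\int_0^\infty x^{q-1}h^{(n-1)q}\,dx\right)^{1/q}=\frac{n\beta}{c}V^{1/p}\|f\|_{p,q}=V\kappa_q\|f\|_{p,q}.$$

For optimality, consider Example \ref{ex_small}. Whatever $C$ is,
$$\lim_{\varepsilon\to0}\frac{\Ent(\phi_\varepsilon)+C\JJ(\phi_\varepsilon)}{\|\phi_\varepsilon\|_{p,q}}=\binom{nq}{q}^{1/q}A(E)e^{1/n}V^{-1/n},$$
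and the infimum of this number over all Koll\'ar components is $\kappa_q$.
\end{proof}

\begin{remark}
The case $q=1$ does not follow from the case $q=p$, even up to a constant. In Example \ref{ex_small}, replace the path with $(\gamma(\tau)E)_{\tau\leq0}$, where $\gamma$ is a convex, rational, piecewise affine approximation of $\varepsilon((1-\tau)^{-1/(n-1)}-T^{-1/(n-1)})_+$. As $T\to\infty$, $\JJ$ stays bounded, while the norm $\|\cdot\|_{p,q}$ grows like $(\log T)^{1/q}$.
\end{remark}

\subsection{Proof of the main result.}

\begin{theorem}\label{thm_main}
Let $\|\cdot\|$ be a symmetric norm. Then $(X,B;L)$ is $\|\cdot\|$-uniformly K-stable if and only if it is uniformly K-stable and $\|\cdot\|$ is bounded by a multiple of $\|\cdot\|_{p,1}$ when $(X,B)$ is klt, and by a multiple of $\|\cdot\|_1$ when it is not.
\end{theorem}
\begin{proof}
\textit{Sufficiency.} Only the klt case needs an argument. If $\Mab\geq\delta\JJ$, then Theorem \ref{thm_sobolev} and Lemma \ref{lem_mabent} give
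$$\kappa_1\|\phi\|_{p,1}\leq\Mab(\phi)+C\JJ(\phi)\leq(1+C/\delta)\Mab(\phi),$$
and $\kappa_1>0$.

\bigskip\noindent\textit{Necessity.} Assume $\Mab\geq\delta\|\cdot\|$. By Lemma \ref{lem_sym}(1), the pair is uniformly K-stable. It is then log canonical by Theorem \ref{thm_bhj}, so that perimeters are nonnegative.

Let $\phi$ be a nontrivial test configuration. The function $f:=\lmax-\lambda$ vanishes outside a set of measure $\sigma:=\nu(\lambda<\lmax)>0$, and $\|f\|_1=\JJ(\phi)$. By Lemma \ref{lem_mabent},
$$\|f\|\leq\|\phi\|+\JJ(\phi)\leq C(\Ent(\phi)+\JJ(\phi)).$$
Lemma \ref{lem_sym}(1) then bounds the fundamental function of the norm:
\begin{equation}\label{eq_fund}
\psi(\sigma)\leq C\sigma\left(1+\frac{\Ent(\phi)}{\JJ(\phi)}\right).
\end{equation}

If $(X,B)$ is klt, we apply this to Example \ref{ex_small}, for a fixed $E$. There $\sigma=e\varepsilon^n/V$ and $\Ent/\JJ=(n+1)A(E)/\varepsilon$, so that $\psi(\sigma)\leq C'\sigma^{1/p}$.

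If $(X,B)$ is not klt, Theorem \ref{thm_bhj} provides a nontrivial test configuration with zero entropy. By Proposition \ref{prop_coarea}, its path has $\Per(N_\tau)=0$ for almost all $\tau$, so all its truncations have zero entropy too. For the truncation at $\tau$ we have $\sigma=D(N_\tau)/V$. This is a continuous function of $\tau$, zero for $\tau\ll0$ and positive at $\lmax$. Whenever it is positive, \eqref{eq_fund} gives $\psi(\sigma)\leq C\sigma$.

In both cases, the values of $\sigma$ obtained are dense in an interval $(0,\sigma_0)$. Since $\psi$ is nondecreasing and at most $1$, the bound extends to all $\sigma\in[0,1]$ after enlarging the constant. We conclude with Lemma \ref{lem_sym}(2), for $\alpha=1/p$ and $\alpha=1$ respectively.
\end{proof}

The last assertion of the Main Theorem follows, since for $1<r\leq p$ the $L^r$ norm is bounded by $\|\cdot\|_{p,1}$ but not by any multiple of $\|\cdot\|_1$.

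Because Theorem \ref{thm_sobolev} holds for each test configuration separately, it also applies in the presence of automorphisms. Let $X$ be smooth and $B=0$, and let $\mathbb T$ be a maximal torus of $\mathrm{Aut}(X,L)$. A $\mathbb T$-equivariant test configuration $\phi$ can be twisted by any rational cocharacter $\xi$ of $\mathbb T$, and $\Mab(\phi_\xi)-\Mab(\phi)$ is the Futaki invariant of $\xi$ (see \cite{li2}). Trusiani's theorem \cite[Theorems A and C]{trusiani} states that $c_1(L)$ contains a cscK metric if and only if there is $\delta>0$ with
\begin{equation}\label{eq_trusiani}
\Mab(\phi)\geq\delta\inf_\xi\JJ(\phi_\xi)\qquad\text{for all $\mathbb T$-equivariant }\phi.
\end{equation}
We use this theorem only in the next statement.

\begin{corollary}\label{coro_ytd}
A polarised manifold $(X,L)$ admits a cscK metric in $c_1(L)$ if and only if there is $\delta>0$ such that
$$\DF(\phi)\geq\delta\inf_\xi\|\phi_\xi\|_{n/(n-1)}$$
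for all $\mathbb T$-equivariant test configurations $\phi$.
\end{corollary}
\begin{proof}
As in Section \ref{subsect_tc}, we may replace $\DF$ with $\Mab$. The condition implies \eqref{eq_trusiani}, since $\|\cdot\|_p\geq c_n\JJ$. Conversely, assume \eqref{eq_trusiani}. Applying it to product configurations shows that the Futaki invariant vanishes on $\mathbb T$, so that $\Mab(\phi_\xi)=\Mab(\phi)$. By Theorem \ref{thm_sobolev} and Lemma \ref{lem_mabent},
$$\kappa_p\inf_\xi\|\phi_\xi\|_p\leq\Mab(\phi)+C\inf_\xi\JJ(\phi_\xi)\leq(1+C/\delta)\Mab(\phi).\qedhere$$
\end{proof}

\begin{remark}
In \cite{sze}, the infimum is replaced with the norm of the component of $\lambda$ which is $L^2$-orthogonal to the torus. This gives the same condition. Indeed, the weights of $\bbc^*\times\mathbb T$ on the central fibre have a joint limit distribution, whose second marginal does not depend on $\phi$. The orthogonal projection onto affine functions of the second variable is therefore bounded from $L^1$ to $L^\infty$, uniformly in $\phi$.
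\end{remark}

\subsection{Discussion and open questions.}\,

\bsni\textbf{Local volumes.} If a klt pair satisfies $\DF\geq\delta\|\cdot\|_p$, then $\delta\leq\kappa_p$ by Lemma \ref{lem_mabent} and the optimality in Theorem \ref{thm_sobolev}. Equivalently,
$$\nvol(x)\geq\binom{n+p}{p}^{1-n}\delta^nV\qquad\text{for all }x\in X.$$
The stability constant at the critical exponent thus controls the singularities, for any polarisation. This can be compared with Liu's bound for K-semistable Fano varieties \cite{liu}.

\bsni\textbf{Small test configurations.} If $\sigma=\nu(\lambda<\lmax)$, H\"older's inequality gives $\JJ(\phi)\leq\sigma^{1/n}(\|\phi\|_p+\JJ(\phi))$. By Theorem \ref{thm_sobolev}, every polarised klt pair, stable or not, therefore has a number $\sigma_0>0$ such that $\DF(\phi)>0$ whenever $0<\sigma\leq\sigma_0$. A destabilising test configuration must move a definite proportion of the sections.

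\bsni\textbf{Extremals.} The inequality $\inf\Mab/\|\cdot\|_p\leq\kappa_p$, with the infimum over nontrivial test configurations, has the same form as Aubin's bound for the Yamabe constant. In that setting, strict inequality rules out concentration and yields a minimiser. We do not know whether the same holds here.

\bsni\textbf{Question.} If $\inf\Mab/\|\cdot\|_p<\kappa_p$, is the infimum attained by a non-Archimedean metric of finite energy, in the sense of \cite{bj}?

\end{document}
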